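\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Fl}{\mathbf{F}_\ell}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dimtrg}{\mathrm{dim.trg}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
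\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Jacobian criterion without projectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns spaces of sections of smooth maps to the Fargues--Fontaine curve. We show that they are always locally spatial diamonds, and that they are cohomologically smooth wherever deformation theory predicts. The only hypothesis on the map is separatedness. The method is a form of Newton's iteration that is compatible with \'etale cohomology; it does not use the known quasi-projective case. As an application, we prove a conjecture of Howe on moduli of local shtukas.

Throughout, $E$ is a nonarchimedean local field with uniformizer $\pi$ and residue field $\Fq$ of characteristic $p$, and $\ell \neq p$ is a prime.

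\subsection{The Jacobian criterion}
Let $S$ be a perfectoid space over $\Fq$, and let $X_S$ be its adic Fargues--Fontaine curve. Let $Z \to X_S$ be a smooth map of sous-perfectoid spaces, so $Z$ is locally \'etale over a ball \cite[\S IV.4]{FS}. Write $\cM_Z$ for the v-sheaf sending $T \to S$ to the set of $X_S$-maps $s:X_T \to Z$. Let $\cM_Z^\sm \subset \cM_Z$ be the open locus where all Harder--Narasimhan slopes of $s^*T_{Z/X_S}$ are positive.

\begin{theorem}
\label{thm:main}
Let $Z \to X_S$ be smooth and separated.
\begin{enumerate}
\item $\cM_Z$ is a locally spatial diamond, and $\cM_Z \to S$ is compactifiable and locally of finite $\dimtrg$.
\item $\cM_Z^\sm \to S$ is $\ell$-cohomologically smooth. Its dimension at a geometric point $s$ is $\deg s^*T_{Z/X_S}$.
\end{enumerate}
\end{theorem}

Fargues and Scholze proved this when $Z$ is Zariski closed in an open subset of a projective space over $X_S$ \cite[Theorem IV.4.2]{FS}. That result supplies the smooth charts of $\mathrm{Bun}_G$ on which their sheaf theory rests. They define $\cM_Z$ for all smooth $Z$, but leave even (1) open in that generality. Projectivity is essential to their argument, which embeds $\cM_Z$ into spaces built from Banach--Colmez spaces. A typical $Z$, on the other hand, is obtained by glueing a polydisc over an annulus to itself using arbitrary convergent power series. There is no reason for it to be quasi-projective, even near a section.

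The criterion has since been extended to quotient stacks of quasi-projective schemes by Hamann \cite{Hamann}, and to motivic coefficients by Scholze \cite{Motivic}. Howe has placed it in a general theory of tangent bundles \cite{Inscription}. These works retain the quasi-projectivity hypothesis in the criterion. We do not consider stacks or motives here.

\subsection{Local structure}
The proof also describes $\cM_Z$ near a point.

\begin{theorem}
\label{thm:local}
In Theorem \ref{thm:main}, let $S = \Spa(C,\cO_C)$ with $C$ algebraically closed. Let $s \in \cM_Z(S)$, and suppose that $s^*T_{Z/X_S}$ has rank $r$ and degree $d$.
\begin{enumerate}
\item Suppose that all slopes of $s^*T_{Z/X_S}$ exceed $-k$, for an integer $k \geq 0$. Then a neighbourhood of $s$ is the zero locus of $rk$ functions on a cohomologically smooth spatial diamond of dimension $d+rk$.
\item If all slopes are positive, then $s$ has a basis of quasi-compact open neighbourhoods $U$ with $R\Gamma(U,\Fl) \simeq \Fl$ and $R\Gamma_c(U,\Fl) \simeq \Fl[-2d]$.
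\end{enumerate}
\end{theorem}

The functions in (1) take values in affine lines over untilts of $C$. This is the analogue of a Kuranishi chart \cite{Kuranishi}. Part (2) says that small neighbourhoods have the cohomology of a ball; we are not aware of a proof in the literature even for projective $Z$.

\subsection{Schemes}
For affinoid $S$, write $X_S^\alg$ for the schematic curve. Combining Theorem \ref{thm:main} with Tannaka duality gives an algebraic form of the criterion.

\begin{corollary}
\label{cor:schemes}
Let $S$ be affinoid, and let $Z \to X_S^\alg$ be a smooth, separated and quasi-compact map of schemes. Then the functor $T \mapsto \Hom_{X_S^\alg}(X_T^\alg,Z)$ on affinoid perfectoid $S$-spaces is a v-sheaf, and satisfies both conclusions of Theorem \ref{thm:main}.
\end{corollary}

\subsection{Local shtukas}
Assume that $E$ has characteristic $0$. Fix a connected reductive group $G$ over $E$ with derived group $G'$, a conjugacy class $\mu$ of cocharacters, and $b \in B(G,\mu^{-1})$. Let $\Sht \to \Spd\,\mathbf{C}_p$ be the space of one-legged shtukas at infinite level. It parametrizes modifications $\cE_1 \dashrightarrow \cE_b$ of $G$-bundles of type $\mu$. Let $\Sht^\tau$ be the locus where the induced modification of $G/G'$-bundles is a given one, $\tau$.

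Following \cite{Howe}, call a geometric point \emph{very special} if the stabilizer in $G'(E)$ of its Hodge--Tate period, a point of the $B_\dR^+$-Grassmannian, is not discrete. These points form a closed subset.

\begin{theorem}
\label{thm:shtukas}
The complement of the very special locus in $\Sht^\tau$ is $\ell$-cohomologically smooth over $\Spd\,\mathbf{C}_p$, of dimension $\langle 2\rho_G,\mu\rangle$.
\end{theorem}

Here $2\rho_G$ is the sum of the positive roots and $\mu$ is taken dominant. The smoothness was conjectured by Howe \cite[\S 1.1]{Howe}. It was known for Rapoport--Zink spaces of EL type, by Ivanov and Weinstein \cite{IW} for basic $b$ and by Howe for all $b$. Theorem \ref{thm:shtukas} covers all groups, and $\mu$ need not be minuscule.

\subsection*{Sketch of proofs}
Near a section, $Z$ is a small nonlinear perturbation of a bundle of polydiscs. So $\cM_Z$ is locally the space $M$ of solutions of an equation $Lf = N(f)$. Here $L$ is a linear map between sheaves of Banach spaces whose kernel is the Banach--Colmez space of $s^*T_{Z/X_S}$, and $N$ is a contraction. Suppose that the slopes are positive, so $L$ is surjective. The usual implicit function theorem needs a splitting of $L$, and in general we have none as a map of sheaves.

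We therefore keep all the approximate solutions. Let $M_n$ be the sheaf of solutions modulo $\rho^n$, where $\rho$ is a suitable power of $\pi$. Then $M = \lim M_n$, and $M_{n+1} \to M_n$ is a torsor under $K/\rho K$ for a lattice $K$ in the Banach--Colmez space. The lattice can be chosen to have the cohomology of a ball. It follows that the fibres of $M \to M_n$ have the cohomology of a ball, with and without supports. The $M_n$ are highly non-separated, but they have smooth covers by open subsets of affine spaces. Together these facts give Poincar\'e duality on $M$. Nonpositive slopes are handled by allowing poles.

Some ingredients have precedents. Polydisc neighbourhoods of a section and a fixed point argument occur in the proof of formal smoothness in \cite[\S IV.4]{FS}. Tubular neighbourhoods over a field go back to Kiehl \cite{Kiehl}. Quotients by small open subgroups are used in a related way by Heuer \cite{Heuer}.

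For Theorem \ref{thm:shtukas}, we identify $\Sht^\tau$ with the space of sections of a homogeneous space over the curve. Its tangent bundle turns out to be the one whose slopes were analysed by Howe.

\subsection*{An outline of the paper}
In \S \ref{sec:limits} we give a criterion for an inverse limit to be smooth, and in \S \ref{sec:ift} we apply it to the equation $Lf=N(f)$. The reduction to this equation occupies \S \ref{sec:tubes}. Theorems \ref{thm:main} and \ref{thm:local} are proved in \S \ref{sec:sections}, and Corollary \ref{cor:schemes} and Theorem \ref{thm:shtukas} in \S \ref{sec:alg}.

\subsection*{Notation}
We follow \cite{ECD}. All v-sheaves are small, $D(Y)$ means $D_{\mathrm{\acute{e}t}}(Y,\Fl)$, and functors are derived. For maps of v-sheaves, \emph{smooth} means $\ell$-cohomologically smooth. A smooth map $u$ has dimension $d$ if $u^!\Fl$ is locally $\Fl[2d]$. An adic space $Z \to X_S$ is separated if the associated map of diamonds is. We use the following results of \cite{ECD}.
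\begin{enumerate}
\item[(D1)] Pushforward along a qcqs map commutes with base change on $D^+$ (Proposition 17.6).
\item[(D2)] A cofiltered limit of spatial diamonds is spatial. Underlying spaces, qcqs \'etale maps and \'etale cohomology are compatible with such limits (Lemma 11.22, Propositions 11.23 and 14.9). An analytic adic space over $\mathbf{Z}_p$ has the same \'etale site as its diamond (Lemma 15.6).
\item[(D3)] The source of a quasi-compact injection into a locally spatial diamond is a locally spatial diamond (Proposition 11.20).
\item[(D4)] Smooth maps are universally open (Proposition 23.11). A separated map that is representable in locally spatial diamonds and locally of finite $\dimtrg$ is smooth if it is so v-locally on the target (Proposition 23.15).
\item[(D5)] Let $f$ be separated and representable in locally spatial diamonds. Compactifiability of $f$ can be checked on an open cover of the source. Let $g$ be a smooth surjection onto the source of $f$ that has local sections over strictly totally disconnected spaces. If $fg$ is compactifiable, respectively smooth, then so is $f$ (Propositions 22.3 and 23.13).
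\end{enumerate}

In \S\S \ref{sec:limits}--\ref{sec:tubes} everything lives over $* = \Spa(C_0,\cO_{C_0})$, for a complete algebraically closed field $C_0/\Fq$ with pseudo-uniformizer $\varpi$. We suppress Tate twists. The letter $T$ denotes an affinoid perfectoid space. Put
\[ Y_T = \{|\pi|^q \leq |[\varpi]| \leq |\pi|\}, \qquad Y'_T = \{|[\varpi]| = |\pi|\}. \]
These are the sous-perfectoid affinoids $Y_{T,[1,q]}$ and $Y_{T,[1,1]}$ of \cite[\S II.1]{FS}. The curve $X_T$ is obtained by glueing along $\partial_0,\partial_1:Y'_T \to Y_T$, the inclusion and Frobenius. If $T = \Spa(R,R^+)$, the finite sums $\sum [a_i]\pi^i$ with $a_i \in R$ are dense in $\cO(Y_T)$.

Fix distinct numbers $\alpha_1,\alpha_2,\dots \in \mathbf{Z}[1/p] \cap (1/q,1)$. Let $D_{k,T} \subset Y_T$ be the untilt of $T$ cut out by $\pi - [\varpi^{\alpha_k}]$. These divisors are pairwise disjoint and avoid the images of $\partial_0$ and $\partial_1$. For a vector bundle $\cF$ on $X_{C_0}$, set $\BC(\cF)(T) = H^0(X_T,\cF)$. We use the following results of \cite[\S\S II.1--II.2]{FS}, where $C$ is complete and algebraically closed.
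\begin{enumerate}
\item[(F1)] Every vector bundle on $X_C$ is a direct sum of bundles $\cO(\lambda)$. If $\cF$ has negative slopes, then $\BC(\cF)=0$. If $\cF$ has positive slopes, then $H^1(X_T,\cF)=0$ for all affinoid $T$, and $\BC(\cF)$ is a smooth locally spatial diamond.
\item[(F2)] The ring of functions on a connected affinoid open in $X_C$ or $Y_C$ is a principal ideal domain. A nonzero function has finitely many zeros.
\end{enumerate}

\section{Smoothness of inverse limits}
\label{sec:limits}

This section contains the cohomological part of the argument, and makes no reference to the curve.

\begin{definition}
A qcqs map $u:Y' \to Y$ of v-sheaves is \emph{acyclic} if $A \to u_*u^*A$ is an isomorphism for all $A \in D^+(Y)$, and the same holds after every base change.
\end{definition}

By (D1), acyclicity is v-local on $Y$, and it can be tested on global sections over strictly totally disconnected spaces. If $v$ is acyclic and $u$ is qcqs, then $u$ is acyclic if and only if $uv$ is. A closed disc $u:\B \to *$, either perfectoid or rigid over an untilt of $C_0$, is acyclic. Indeed, $u$ is smooth and $u_!u^!\Fl \simeq \Fl$ \cite[\S 24]{ECD}, so $u^*$ is fully faithful after any base change.

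\begin{notation}
\label{not:tower}
Let $M$ be a spatial diamond and $f:M \to T$ a compactifiable map of finite $\dimtrg$. Let $M = \lim M_n$ for a tower of v-sheaves with $M_0 = T$. Assume that each $g_n:M \to M_n$ is surjective, and that the diagonal of each $M_n \to T$ is a quasi-compact open immersion.
\end{notation}

For any $V \to M_n$, the fibre product $M \times_{M_n} V$ is open in $M \times_T V$, and the inclusion is quasi-compact. So $g_n$ is compactifiable, representable in spatial diamonds, and of finite $\dimtrg$. The example to keep in mind is a closed disc, written as the limit of its quotients by smaller discs.

\begin{theorem}
\label{thm:limit}
In Notation \ref{not:tower}, assume the following for all $n \geq 1$.
\begin{enumerate}
\item[(a)] The map $g_n$ is acyclic.
\item[(b)] The object $g_{n!}\Fl$ is v-locally isomorphic to $\Fl[-2d]$.
\item[(c)] Every point of $M_n$ is in the image of a $T$-map $V \to M_n$, where $V$ is open in a perfectoid affine space over $T$.
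\end{enumerate}
Then $f$ is smooth of dimension $d$.
\end{theorem}

We first record two consequences of the continuity of cohomology.

\begin{lemma}
\label{lem:continuity}
In Notation \ref{not:tower}, the following hold.
\begin{enumerate}
\item For $B \in D^+(M)$, the natural map $\colim g_n^*g_{n*}B \to B$ is an isomorphism.
\item If every $M_{n+1} \to M_n$ is acyclic, then so is every $g_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R_n^k$ be the $(k+1)$-fold fibre product of $M$ over $M_n$. It is a spatial diamond, and $\lim_n R_n^k = M$ via the diagonal.

(1) By (D1), we have $g_n^*g_{n*}B = \mathrm{pr}_{1*}\mathrm{pr}_2^*B$, for the projections $R_n^1 \to M$. Let $U \to M$ be qcqs and \'etale. By (D2), $\colim R\Gamma(U \times_M R_n^1,\mathrm{pr}_2^*B) = R\Gamma(U,B)$, as required.

(2) After base change to a strictly totally disconnected space over $M_n$, we may assume that $n=0$, and it suffices to compare global sections. Let $A \in D^+(T)$. Descent along $g_m$ and (D2) give
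\[ R\Gamma(T,A) = \colim_m R\Gamma(M_m,A) = \colim_m \mathrm{Tot}\, R\Gamma(R_m^\bullet,A) = R\Gamma(M,A). \]
The colimit commutes with the totalization because the terms are uniformly bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
For a map $u$ for which $u^!$ is defined, let $\tau_u(A):u^!\Fl \otimes u^*A \to u^!A$ be the natural map. These maps are compatible with composition, and they are isomorphisms if $u$ is smooth. Our hypotheses are stable under base change in $T$. So it is enough to show that $f^!\Fl$ is locally $\Fl[2d]$ and that $\tau_f$ is an isomorphism. Since $f_!$ has finite cohomological dimension, $f^!$ preserves $D^+$.

\emph{Step 1: the pushforward of $f^!$.} Take $v:V \to M_n$ as in (c), with $V$ affinoid and of dimension $N$ over $T$. The diagonal of $M_n \to T$ is open, so $v$ is smooth. Hence these maps form a v-cover of $M_n$.

Let $a:V \to T$ be the structure map. Let $w$ and $g$ be the projections from $M \times_{M_n} V$ to $M$ and $V$. Both $a$ and $w$ are open subsets of relative affine $N$-spaces, so $a^! = a^*[2N]$ and $w^! = w^*[2N]$. As $fw = ag$, we obtain $w^*f^!A \simeq g^!a^*A$, and this identifies $w^*\tau_f(A)$ with $\tau_g(a^*A)$. By (D1) and Verdier duality,
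\[ v^*g_{n*}f^!A \simeq g_*g^!a^*A \simeq \RHom(g_!\Fl,a^*A) \]
for $A \in D^+(T)$. By (b), the object $\omega_n := g_{n*}f^!\Fl$ is therefore v-locally $\Fl[2d]$.

\emph{Step 2: the dualizing complex.} Let $u:M_{n+1} \to M_n$ be a transition map with $n \geq 1$. It is acyclic by (a), and $\omega_n = u_*\omega_{n+1}$. The counit $\epsilon:u^*\omega_n \to \omega_{n+1}$ is a map of shifted local systems of rank one. So it vanishes on an open and closed subsheaf $\Omega \subset M_{n+1}$, and is an isomorphism elsewhere.

Since $H^0(M_n,\Fl) = H^0(M_{n+1},\Fl)$, the subsheaf $\Omega$ is pulled back from $M_n$. The map $u_*\epsilon:\omega_n \to \omega_n$ is an isomorphism by acyclicity, so $\Omega$ is empty. Lemma \ref{lem:continuity}(1) now shows that $f^!\Fl \simeq g_n^*\omega_n$ for all $n \geq 1$.

\emph{Step 3: the map $\tau_f$.} For $B \in D^+(V)$, consider the composite
\[ g_*g^!\Fl \otimes B \longrightarrow g_*(g^!\Fl \otimes g^*B) \xrightarrow{\ g_*\tau_g(B)\ } g_*g^!B. \]
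By Step 2, $g^!\Fl$ is pulled back from $V$, so the first arrow is an isomorphism by (a). The composite is the natural map $\RHom(g_!\Fl,\Fl) \otimes B \to \RHom(g_!\Fl,B)$, which is an isomorphism by (b). So $g_*\tau_g(B)$ is an isomorphism.

By Step 1, $g_{n*}\tau_f(A)$ is then an isomorphism for all $n \geq 1$ and $A \in D^+(T)$. By Lemma \ref{lem:continuity}(1), so is $\tau_f(A)$. Both sides of $\tau_f$ commute with Postnikov limits, which gives the result for all $A$.
\end{proof}

\section{An implicit function theorem}
\label{sec:ift}

Let $\cF$ be a vector bundle on $X_{C_0}$, and choose bases of $\cF$ over $Y_{C_0}$ and $Y'_{C_0}$. Put $P(T) = \cF(Y_T)$ and $P'(T) = \cF(Y'_T)$. Let $P^+ \subset P$ and $P'^+ \subset P'$ be the subsheaves of sections with coordinates in $\cO^+$. The map
\[ L = \partial_1^* - \partial_0^*:P(T) \to P'(T) \]
computes $R\Gamma(X_T,\cF)$. Call a map $N:P^+_T \to P'_T$ of v-sheaves over $T$ \emph{$m$-small} if it takes values in $\pi^mP'^+$, and if for all $n \geq 0$
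\[ f-g \in \pi^nP^+ \quad \Longrightarrow \quad N(f)-N(g) \in \pi^{m+n}P'^+. \]
In this section we prove:

\begin{theorem}
\label{thm:ift}
Suppose that $\cF$ has positive slopes and degree $d$. There are integers $a,m \geq 0$ and an open $\cO_E$-submodule $\Lambda \subset P$, with $\pi^aP^+ \subset \Lambda \subset P^+$, having the following property. For every $T$ and every $m$-small $N$, the sheaf
\[ M = \{ f \in \Lambda_T : Lf = N(f) \} \]
is a spatial diamond, smooth over $T$ of dimension $d$.

Moreover, every section $T \to M$ is the intersection of a decreasing sequence of quasi-compact opens $U_n \subset M$ such that $u_n:U_n \to T$ is acyclic and $u_{n!}\Fl \simeq \Fl[-2d]$.
\end{theorem}

\subsection{Uniform estimates}
A \emph{Banach sheaf} on an affinoid $T_0$ is a finite direct sum $V$ of v-sheaves $T \mapsto \cO(W_T)$. Here $W$ is either a rational subset of a ball over $Y_{T_0}$, or one of the $D_{k,T_0}$. Define $V^+ \subset V$ using $\cO^+$. The spaces $W_T$ are uniform, so $V(T)$ is an $E$-Banach space in which $V^+(T)$ is open and bounded. Maps of Banach sheaves are required to be $E$-linear and continuous on sections.

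\begin{lemma}
\label{lem:banach}
\begin{enumerate}
\item Let $W$ be as above and let $\Omega \subset W$ be open. The condition that $W_T \to W$ factor through $\Omega$ is represented by an open subset of $T_0$. In particular, $V^+ \subset V$ is open.
\item Let $V_1 \xrightarrow{\delta} V_2 \xrightarrow{\delta'} V_3$ be a complex of Banach sheaves. There is an integer $c$ such that $\pi^c\delta(V_1^+) \subset V_2^+$. If the complex is exact on every affinoid $T$, we can also arrange that $\pi^c(V_2^+(T) \cap \ker \delta') \subset \delta(V_1^+(T))$ for all $T$.
\item Let $H \subset V$ be the kernel of a map of Banach sheaves, and let $K \subset H$ be an open subsheaf containing $0$. Then $H \cap \pi^aV^+ \subset K$ for $a \gg 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The image of $|W| \setminus |\Omega|$ in $|T_0|$ is pro-constructible, so its closure is its set of specializations. The condition says that $T \to T_0$ avoids this image. As the image of $|T|$ is stable under generization, this is the same as avoiding the closure.

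For the other parts, suppose given affinoids $T_n = \Spa(R_n,R_n^+)$ over $T_0$. Let $T$ be the affinoid perfectoid space with $R^+ = \prod R_n^+$ and $R = R^+[1/\varpi]$. Each $T_n$ is open and closed in $T$, so $V^+(T_n)$ is a direct factor of $V^+(T)$.

(2) For a single $T$, a constant exists by continuity and the open mapping theorem. If no constant works for all $T$, choose $T_n$ on which the constant $n$ fails. A constant for the product $T$ works for every $T_n$, which is a contradiction.

(3) Otherwise there are $y_n \in H(T_n) \cap \pi^nV^+(T_n)$ with $y_n \notin K(T_n)$. Extend $y_n$ by zero to the product $T$. The series $y = \sum y_n$ converges in $H(T)$, and $y$ vanishes at every point outside $\bigcup T_n$. So the closed complement of $y^{-1}(K)$ is covered by the disjoint opens $T_n$. Being quasi-compact, it meets only finitely many of them, which is a contradiction.
\end{proof}

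We also need a remark on sums. Let $V$ be a v-sheaf of abelian groups, $H \subset V$ an open subgroup, and $K \subset V$ a subgroup that is smooth over $*$. Then \emph{the subsheaf $H+K$ is open}. Indeed, for $v \in V(T)$, the locus where $v \in H+K$ is the image of the open subset $\{v-k \in H\} \subset T \times K$ under the smooth projection to $T$.

\subsection{Lattices in Banach--Colmez spaces}

\begin{proposition}
\label{prop:lattice}
If $\cF$ has positive slopes and degree $d$, then there is a quasi-compact open $\cO_E$-submodule $K \subset \BC(\cF)$ such that $K \to *$ is acyclic and $R\Gamma_c(K,\Fl) \simeq \Fl[-2d]$.
\end{proposition}
\begin{proof}
Let $E_h/E$ be unramified of degree $h$. A stable bundle $\cO(e/h)$ is the pushforward of the line bundle $\cO(e)$ on the curve for $E_h$. So (F1) gives a chain $\cF_0 \subset \cF_1 \subset \dots \subset \cF_t = \cF$ of bundles with positive slopes, in which $\cF_0$ is a sum of bundles $\cO(1/h)$ and each $\cF_i/\cF_{i-1}$ is $\cO_{D_1}$.

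The space $\BC(\cO(1/h))$ is the open perfectoid disc, with module structure given by the Lubin--Tate law of $E_h$ \cite[Proposition II.2.2]{FS}. This law has integral coefficients, so a closed disc around $0$ is a submodule. Taking products gives a quasi-compact, open and acyclic submodule of $\BC(\cF_0)$, smooth of dimension $\deg \cF_0$.

Suppose that $K' \subset \BC(\cF_{i-1})$ has been constructed. By (F1), there is an exact sequence
\[ 0 \to \BC(\cF_{i-1}) \to \BC(\cF_i) \to \A \to 0, \]
where $\A$ is the diamond of the affine line over $D_1$. Let $P$ be the Banach sheaf of $\cF_i$, and put $H = \BC(\cF_i) \cap \pi^aP^+$. By Lemma \ref{lem:banach}(3), we have $H \cap \BC(\cF_{i-1}) \subset K'$ for large $a$. Then $H+K'$ is an open submodule of $\BC(\cF_i)$ that meets $\BC(\cF_{i-1})$ exactly in $K'$.

The map to $\A$ is smooth, so the image of $H+K'$ is open and contains a closed disc around $0$. Let $K \subset H+K'$ be the preimage of this disc. It is a $K'$-torsor over the disc. Hence it is quasi-compact, acyclic, and smooth of dimension $\deg \cF_i$.

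Finally, the dualizing complex of the smooth group $K \subset \BC(\cF)$ is translation invariant, so it is the constant sheaf $\Fl[2d]$. By Verdier duality and acyclicity, the dual of $R\Gamma_c(K,\Fl)$ is $\Fl[2d]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ift}}
Write $\BC = \BC(\cF) = \ker L$.

\emph{Step 1: the constants.} Take $K$ as in Proposition \ref{prop:lattice}. Since $K$ is quasi-compact, we may multiply it by a power of $\pi$ and assume that $K \subset P^+$. By Lemma \ref{lem:banach}(3), choose $a$ with $\BC \cap \pi^aP^+ \subset K$. Put
\[ \Lambda = K + \pi^aP^+, \qquad \Lambda' = L(\Lambda), \qquad \rho = \pi^{a+1}, \]
where the sum and the image are formed in v-sheaves. Then $\Lambda$ is open in $P$, and $0 \to K \to \Lambda \to \Lambda' \to 0$ is exact. The map $L$ is surjective on affinoids by (F1). So Lemma \ref{lem:banach}(2) gives $c$ with $\pi^cP'^+ \subset \Lambda' \subset \pi^{-c}P'^+$.

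Choose $k$ such that $\cF(-D_1-\dots-D_k)$ has negative slopes. Then the evaluation map $\ev:P \to V := \bigoplus_{j \leq k} \cF|_{D_j}$ is injective on $\BC$. We claim that there is an integer $c'$ such that
\begin{equation}
\label{eq:apriori}
f \in P^+, \quad \ev(f) = 0, \quad Lf \in \pi^{c'}P'^+ \quad \Longrightarrow \quad f \in \pi P^+.
\end{equation}
The quasi-compact opens $\pi^{-a}K \cap \ev^{-1}(\pi^nV^+)$ of the spatial diamond $\pi^{-a}K$ have intersection $0$. So one of them, say for $n=n_0$, lies in $\pi P^+$. If $c'$ is large, Lemma \ref{lem:banach}(2) lets us write $f = x+g$ with $x \in \BC$, $g \in \pi P^+$ and $\ev(g) \in \pi^{n_0}V^+$. Then $x \in \BC \cap P^+ \subset \pi^{-a}K$ and $\ev(x) = -\ev(g)$. Hence $x \in \pi P^+$, proving \eqref{eq:apriori}.

Take $m \geq \max(c',a+c+1)$. If $N$ is $m$-small, then $N(\Lambda) \subset \rho\Lambda'$, and
\begin{equation}
\label{eq:contraction}
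f-g \in \rho^n\Lambda \quad \Longrightarrow \quad N(f)-N(g) \in \rho^{n+1}\Lambda'.
\end{equation}

\emph{Step 2: the tower.} Let $M_n \subset (\Lambda/\rho^n\Lambda)_T$ be defined by the equation $Lf = N(f)$ in $\Lambda'/\rho^n\Lambda'$. Put $\bar K = K/\rho K$. Suppose that $f \in \Lambda$ represents a section of $M_n$. By \eqref{eq:contraction}, its lifts to $M_{n+1}$ are the $f+\rho^nh$ with $h \in \Lambda/\rho\Lambda$ and
\[ Lh = \rho^{-n}(N(f)-Lf) \quad \text{in } \Lambda'/\rho\Lambda'. \]
Since $\Lambda'$ has no $\rho$-torsion, the sequence $0 \to \bar K \to \Lambda/\rho\Lambda \to \Lambda'/\rho\Lambda' \to 0$ is exact. So $M_{n+1} \to M_n$ is a $\bar K$-torsor.

The sheaf $\bar K$ is quasi-compact, and its zero section is a quasi-compact open immersion. It is acyclic over $*$, because both $K \to *$ and the $\rho K$-torsor $K \to \bar K$ are. Consequently the transition maps are acyclic, and the diagonal of $M_n \to T$ is a quasi-compact open immersion.

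We use repeatedly that a countable tower of affinoid v-covers has an affinoid v-cover as its limit. A section of $\lim M_n$ therefore lifts, over some affinoid v-cover $T'$, to a Cauchy sequence in $\Lambda(T')$. This group is open and bounded in $P(T')$, so the sequence converges to a section of $M$. Thus $M = \lim M_n$. The same principle shows that $M \to M_n$ is surjective. Choosing affinoid covers $T_{n+1} \to T_n \times_{M_n} M_{n+1}$ inductively, we get a cover $\lim T_n \to M$, so $M$ is quasi-compact.

\emph{Step 3: $M$ is a diamond.} Let $f,g$ be sections of $M$ with $\ev(f) = \ev(g)$. If $f-g \in \pi^nP^+$, then $L(f-g) = N(f)-N(g) \in \pi^{m+n}P'^+$. By \eqref{eq:apriori}, $f-g \in \pi^{n+1}P^+$. Hence $f=g$.

So $\ev$ is a quasi-compact injection of $M$ into $V_T$, which is a product of affine lines. By (D3), $M$ is a spatial diamond. It is separated and of finite $\dimtrg$ over $T$. The Banach spaces $P(R,R^+)$ and $P'(R,R^+)$ do not depend on $R^+$. Hence the canonical compactification of $M$ over $T$ maps to $P$, and $M$ is the preimage of the open subsheaf $\Lambda$. So $M \to T$ is compactifiable, and we are in the situation of Notation \ref{not:tower}.

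\emph{Step 4: smoothness.} We check the hypotheses of Theorem \ref{thm:limit}. Condition (a) follows from Lemma \ref{lem:continuity}(2).

Condition (b) is v-local, so we may change the base and assume given $f_0 \in M(T)$. Put $U_n = \{f \in M: f-f_0 \in \rho^n\Lambda\}$, with structure map $u_n:U_n \to T$. This is the fibre of $g_n$ through $f_0$, and we must compute $u_{n!}\Fl$ for $n \geq 1$.

Topologically nilpotent functions lie in $\cO^+$, so
\[ \rho\Lambda(R,R^\circ) \subset \pi^{a+1}P^+(R,R^\circ) \subset \pi^aP^+(R,R^+) \subset \Lambda(R,R^+). \]
Hence the open immersion $j:U_n \to U_{n-1}$ extends to the canonical compactification of $U_n$ over $T$. The extension is proper, and therefore $u_{n!}\Fl = u_{n-1,*}\,j_!\Fl$.

The section $f_0$ identifies the fibre of $M_n \to M_{n-1}$ with $\bar K_T$. So $g_n$ restricts to an acyclic map $\gamma:U_{n-1} \to \bar K_T$, and $U_n$ is the preimage of the zero section $e:T \to \bar K_T$. Writing $w:\bar K_T \to T$ for the projection, we find
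\[ u_{n!}\Fl = w_*\gamma_*\gamma^*e_!\Fl = w_*e_!\Fl. \]
The right side does not involve $N$ or $f_0$. When both are zero, $U_n = \rho^nK_T \simeq K_T$. So $u_{n!}\Fl \simeq \Fl[-2d]$ by Proposition \ref{prop:lattice}. This proves (b), as well as the last assertion of the theorem.

For (c), use the sums $\sum_{|i| \leq t}[a_i]\pi^i$ in each coordinate to define a map $\theta_t$ from a perfectoid affine space to $P$. The conditions
\[ \theta_t \in \Lambda, \qquad L\theta_t - N(\theta_t) \in \rho^n\pi^cP'^+ \]
define an open subset of this affine space over $T$, and this subset maps to $M_n$. Every point of $M_n$ lifts to a geometric point $f$ of $M$. A sufficiently close approximation of $f$ by finite sums satisfies the two conditions and has the same image in $M_n$. \qed

\section{Tubular neighbourhoods}
\label{sec:tubes}

Let $S$ be affinoid over $*$, and let $Z \to X_S$ be smooth. Fix a geometric point $x = \Spa(C,C^+) \to \cM_Z$, given by a section $s$. By (F1), we may identify $s^*T_{Z/X_S}$ with the pullback of a bundle $\cE$ of rank $r$ on $X_{C_0}$. Choose a basis of $\cE$ over $Y_{C_0}$, and use its pullback along $\partial_1$ as a basis over $Y'_{C_0}$. In coordinates, the map $L$ for $\cE$ becomes
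\[ Lf = f \circ \partial_1 - A \cdot (f \circ \partial_0), \qquad A \in \mathrm{GL}_r(\cO(Y'_{C_0})). \]
We now put $\cM_Z$ into the form treated in \S \ref{sec:ift}.

\begin{proposition}
\label{prop:tube}
For every $m \geq 1$, there are a rational subset $T$ of a finite dimensional perfectoid ball over $S$, a lift $x \to T$, a power series $\nu \in \pi^m\cO^+(Y'_T)\langle z_1,\dots,z_r\rangle^r$, and an open immersion
\[ W_0 := \{ f \in P^+_T : Lf = \nu(f \circ \partial_0) \} \longrightarrow \cM_Z \times_S T \]
under which $s$ corresponds to an element of $\pi^mP^+(x)$.
\end{proposition}

In the proof, $\B$ is the closed unit polydisc of dimension $r$. Congruences between maps to $\A^r$ are understood with respect to $\cO^+$.

\begin{proof}
Using all elements of $C^+$ as coordinates, embed $x$ as a Zariski closed subspace of an infinite dimensional ball over $S$. This writes $x$ as a cofiltered limit of rational subsets $T_j$ of finite dimensional balls, with $\colim \cO(T_j) \to C$ surjective.

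Let $W$ be a rational subset of a ball over some $Y_{T_j}$. Then $W_x = \lim W_{T_j}$ on the level of diamonds, and $\colim \cO(W_{T_j})$ is dense in $\cO(W_x)$. By (D2), a factorization through an open subset that holds over $x$ holds over $T_j$ for large $j$. This applies in particular to congruences. Likewise, a lift through a qcqs \'etale map that is given over $x$ comes from some $T_j$.

\emph{Step 1: local charts over $x$.} Put $Z_Y = Z \times_{X_S} Y_S$; we omit further base changes from the notation. Choose a finite rational cover $\{U_i\}$ of $Y_x$ such that $s(U_i)$ lies in an affinoid open $Z_i \subset Z_Y$ having an \'etale map $e_i:Z_i \to \A^r$. The differential of $e_i$ and the basis of $\cE$ give a matrix $J_i \in \mathrm{GL}_r(\cO(U_i))$. Put $\lambda_i(z) = e_i(s) + J_iz$.

Along the zero section, $s$ is a lift of $\lambda_i$ through $e_i$. The zero section is the limit of the polydiscs $\pi^n\B_{U_i}$, so by (D2) the lift extends to a map $\iota_i$ from one of them to $Z_i$. It is an open immersion, since $\lambda_i$ is one and $e_i$ is \'etale.

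These charts overlap in two ways. Over $U_i \cap U_k$ we compare $\iota_i$ with $\iota_k$. Over $\partial_0^{-1}U_i \cap \partial_1^{-1}U_k \subset Y'_x$ we compare $\partial_0^*\iota_i$ with $\partial_1^*\iota_k$. We write $\iota_k^{-1}\iota_i$ for the transition map in either case. It is defined on a small polydisc, and is a power series of the form $z+O(z^2)$ in the first case and $Az+O(z^2)$ in the second.

Fix $a \geq 0$ such that $\pi^aA$ has entries in $\cO^+$. Given $n \geq 1$, for all sufficiently large $N$ the charts $\kappa_i(z) = \iota_i(\pi^Nz)$ are defined on $\B$ and satisfy:
\begin{enumerate}
\item[$(*_n)$] On overlaps of the first kind, $\kappa_k^{-1}\kappa_i$ is defined on $\B$ and is congruent to $z$ modulo $\pi^n$. On overlaps of the second kind, it is defined on $\pi^a\B$ and is congruent to $Az$ modulo $\pi^n$.
\end{enumerate}

\emph{Step 2: the choice of $n$.} By approximating the functions that define the $U_i$, we may assume that they come from a rational cover of $Y_{T_{j_0}}$. For every affinoid $T$ over $T_{j_0}$, the \v{C}ech complex of $\cO$ for the cover $\{\B_{U_{i,T}}\}$ is exact in positive degrees. By Lemma \ref{lem:banach}(2), there is a constant $c \geq 0$, \emph{independent of $T$}, such that $\pi^c$ kills $\check{H}^1$ and $\check{H}^2$ of $\cO^+$ for this cover. Choose $n > 2c$ with $n \geq m+c+2a$, and then choose $N$ such that $(*_n)$ holds.

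\emph{Step 3: spreading out.} By density, there are affine-linear maps $\lambda'_i$, defined over some $T_j$, which over $x$ take the form $\lambda'_i(z) = \lambda_i(\pi^N\beta_i(z))$ with $\beta_i \equiv z$ modulo $\pi^{n+a}$. The charts $\kappa_i\beta_i$ lift $\lambda'_i|_{\B}$ through $e_i$, and they still satisfy $(*_n)$.

Take $T = T_j$ with $j$ large. Then the $\lambda'_i$ have invertible linear part over $T$. The lifts $\kappa_i\beta_i$ come from open immersions $\kappa'_i:\B_{U_{i,T}} \to Z_Y$, and these satisfy $(*_n)$ over $T$.

\emph{Step 4: glueing.} Apply Lemma \ref{lem:cartan} below to the cocycle $g_{ik} = \kappa_i'^{-1}\kappa'_k$. We get automorphisms $h_i \equiv z$ modulo $\pi^{n-c}$ such that the maps $\kappa'_ih_i$ glue to an open immersion $\kappa:\B_{Y_T} \to Z_Y$.

By the second half of $(*_n)$, the map $\gamma = (\partial_1^*\kappa)^{-1}(\partial_0^*\kappa)$ is defined on $\pi^a\B_{Y'_T}$, and is congruent to $Az$ modulo $\pi^{n-c-a}$. So
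\[ \nu(z) := \pi^{-a}\gamma(\pi^az) - Az \]
is divisible by $\pi^m$.

The sections that map all of $Y$ into $\kappa(\pi^a\B)$ form an open subsheaf of $\cM_Z \times_S T$, by Lemma \ref{lem:banach}(1). Such a section is $\kappa(\pi^af)$ for a unique $f \in P^+$. The condition that $\kappa(\pi^af)$ descend from $Y$ to the curve is exactly $Lf = \nu(f \circ \partial_0)$. Finally, $s$ corresponds on $U_i$ to $f = \pi^{-a}h_i^{-1}\beta_i^{-1}(0)$, which is divisible by $\pi^m$.
\end{proof}

It remains to prove the following version of Cartan's lemma. For $n \geq 1$, let $\cG_n(U)$ be the set of maps $z+\pi^nu$ with $u \in \cO^+(U)\langle z\rangle^r$. It is a complete group under composition, and
\[ (z+\gamma) \circ (z+\gamma') \equiv z+\gamma+\gamma' \pmod{\pi^{2n}} \]
for any two of its elements.

\begin{lemma}
\label{lem:cartan}
Let $c$ be as in Step 2, and let $n > 2c$. For every cocycle $g_{ik} \in \cG_n(U_{i,T} \cap U_{k,T})$, there are $h_i \in \cG_{n-c}(U_{i,T})$ with $h_i^{-1}g_{ik}h_k = 1$.
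\end{lemma}
\begin{proof}
Write $g_{ik} = z+\gamma_{ik}$. The \v{C}ech differential $d\gamma$ is divisible by $\pi^{2n}$, so $d\gamma = d\delta$ with $\delta$ divisible by $\pi^{2n-c}$. Then $\gamma-\delta$ is a cocycle divisible by $\pi^n$. So $\gamma_{ik}-\delta_{ik} = \eta_k-\eta_i$, with $\eta$ divisible by $\pi^{n-c}$.

For $h_i = z-\eta_i$, the cocycle $h_i^{-1}g_{ik}h_k$ lies in $\cG_{2n-2c}$. As $2n-2c > n$, we may iterate, and the product of the successive corrections converges.
\end{proof}

\section{Spaces of sections}
\label{sec:sections}

We now prove Theorems \ref{thm:main} and \ref{thm:local}. The assertions of Theorem \ref{thm:main} are local on $S$, so we may take $S$ affinoid with a pseudo-uniformizer $\varpi$. Let $C_0$ be the completed algebraic closure of $\Fq(\!(\varpi)\!)$. The base change of $S$ from $\Fq(\!(\varpi^{1/p^\infty})\!)$ to $C_0$ is a torsor under a profinite group, and the assertions descend along it \cite[Propositions 10.11, 13.4, 22.3, 23.15]{ECD}. So we assume that $S$ lives over $*$.

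Let $Z_k$ be the diamond of $Z \times_{X_S} D_{k,S}$. It is locally spatial and separated over $S$.

\begin{lemma}
\label{lem:identity}
The restriction map $\cM_Z \to \prod_{k \geq 1} Z_k$, with the product taken over $S$, is injective. In particular, $\cM_Z \to S$ is separated.
\end{lemma}
\begin{proof}
Take two sections over $X_T$ with the same image. Since $Z$ is separated, the locus $F \subset |X_T|$ where the associated maps of diamonds agree is closed. Since $X_T$ is uniform, it is enough to show that $F$ is everything. This can be checked at points of rank one, so we may assume that $T = \Spa(C,\cO_C)$ with $C$ algebraically closed.

Near any point of $F$, both sections land in one affinoid open of $Z$, and there $F$ is the zero locus of a set of functions. The curve $X_C$ is quasi-compact and connected. So by (F2), $F$ is finite or all of $X_C$. It contains the infinitely many points $D_{k,C}$.
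\end{proof}

\begin{proposition}
\label{prop:kuranishi}
Let $x$ be a geometric point of $\cM_Z$. Suppose that $s^*T_{Z/X_S}$ has rank $r$, degree $d$, and all slopes greater than $-k$, where $k \geq 0$. Then there are a rational subset $T$ of a perfectoid ball over $S$, a lift $x \to T$, and an open neighbourhood $W$ of $x$ in $\cM_Z \times_S T$, with the following property. The sheaf $W$ is the zero locus of $rk$ functions on a space $M \to T$ as in Theorem \ref{thm:ift}, of dimension $d+rk$.
\end{proposition}
\begin{proof}
Take $\cE$ as in \S \ref{sec:tubes}, and put $\cF = \cE(D_1+\dots+D_k)$. This bundle has positive slopes and degree $d+rk$. The divisors avoid both boundary circles. So $P'_{\cF} = P'_{\cE}$, and the coordinate vector $f \circ \partial_0 \in \cO(Y')^r$ makes sense for all $f \in P_{\cF}$. On affinoids there is an exact sequence
\[ 0 \to P_{\cE} \to P_{\cF} \to \bigoplus_{j \leq k} \cF|_{D_j}. \]
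By Lemma \ref{lem:banach}(2), we can scale the basis of $\cF$ over $Y_{C_0}$ so that $P_{\cF}^+ \cap P_{\cE} \subset P_{\cE}^+$, and so that $f \circ \partial_0$ has entries in $\cO^+$ for $f \in P_{\cF}^+$.

Apply Theorem \ref{thm:ift} to $\cF$, obtaining $\Lambda$ and $m$. Enlarge $m$ so that $\pi^mP_{\cE}^+ \subset \Lambda$. Now let $T$, $\nu$ and $W_0$ be given by Proposition \ref{prop:tube}. The map $N(f) = \nu(f \circ \partial_0)$ on $P^+_{\cF}$ is $m$-small. Let $M$ be its solution space, and put
\[ W = M \cap P_{\cE} = W_0 \cap \Lambda. \]
The first description exhibits $W$ as the locus in $M$ where the $rk$ polar coefficients vanish. The second shows that $W$ is open in $\cM_Z \times_S T$ and contains $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x$ be a geometric point of $\cM_Z$, and take $T$ and $W$ as in Proposition \ref{prop:kuranishi}. Being closed in $M$, the diamond $W$ is spatial, and it is compactifiable and of finite $\dimtrg$ over $S$. Let $U \subset \cM_Z$ be the image of $W$. Since $T \to S$ is smooth, $U$ is an open neighbourhood of $x$ and $W \to U$ is a smooth surjection. In particular, $U$ is quasi-compact.

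The image of $U$ in each $Z_k$ lies in a spatial open $Z'_k$. By Lemma \ref{lem:identity}, the map $U \to \prod Z'_k$ is a quasi-compact injection. Its target is spatial by (D2), so $U$ is a spatial diamond by (D3). It has finite $\dimtrg$ over $S$, because $W$ does and $W \to U$ is surjective.

The map $W \to U$ is a surjective open subset of a relative ball. Such a map has a section over any $\Spa(C,C^+)$ with $C$ algebraically closed \cite[Lemma 9.5]{ECD}. Approximating the coordinates, it has local sections over strictly totally disconnected spaces. By (D5), $U \to S$ is compactifiable. The opens $U$ cover $\cM_Z$, which is separated over $S$, so (1) follows.

If $x$ lies in $\cM_Z^\sm$, we may take $k=0$, so that $W=M$. Let $n$ be the dimension of $T \to S$. Then $W \to S$ is smooth of dimension $d+n$, and $W \to U$ is smooth of dimension $n$. By (D5), $U \to S$ is smooth, necessarily of dimension $d$. This proves (2).
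\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $C_0 = C$, apply Proposition \ref{prop:kuranishi} to $x=s$, and pull back along the lift $S \to T$. This gives (1).

For (2), take $k=0$ and use the opens $U_n$ of Theorem \ref{thm:ift}. They are quasi-compact, and their intersection is the point $s$. So they form a basis of neighbourhoods of $s$ in the spectral space $|M|$.
\end{proof}

\section{Schemes and shtukas}
\label{sec:alg}

\subsection{Algebraization of sections}
We use the Tannaka duality theorem of Bhatt \cite[Theorem 1.5]{Bhatt}. For schemes $V$ and $Z$ with $Z$ qcqs, it says that pullback identifies $\Hom(V,Z)$ with the space of exact symmetric monoidal functors $\Perf(Z) \to \Perf(V)$ between $\infty$-categories of perfect complexes.

\begin{proposition}
\label{prop:gaga}
Let $T$ be affinoid perfectoid and let $Z$ be a qcqs scheme. Every map of locally ringed spaces $X_T \to Z$ factors uniquely through $X_T^\alg$.
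\end{proposition}
\begin{proof}
Pullback $\Perf(X_T^\alg) \to \Perf(X_T)$ is an equivalence. Indeed, vector bundles and their cohomology agree on the two sides \cite[Proposition II.2.7]{FS}. Moreover, every perfect complex on either side is represented by a bounded complex of vector bundles; for $X_T$ this is \cite[Proposition 2.6]{ALB}.

Let $\Phi$ be the set of isomorphism classes of exact symmetric monoidal functors $\Perf(Z) \to \Perf(X_T)$. By Tannaka duality, the composite
\[ \Hom(X_T^\alg,Z) \to \Hom(X_T,Z) \to \Phi \]
is bijective. It remains to see that the second map is injective. Suppose that two maps have isomorphic pullback functors. By Tannaka duality again, they induce the same map $\mathrm{Spec}\,\cO_{X_T,y} \to Z$ for every $y \in X_T$. So they agree on points and on stalks.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schemes}]
Let $Z^{\mathrm{an}} \to X_S$ be the analytification of $Z$, whose construction is local on $Z$ (see \cite[\S IV.4]{FS}). It is smooth and separated, and its tangent bundle is pulled back from $Z$. Its sections over $X_T$ are the maps of locally ringed spaces $X_T \to Z$ over $X_S^\alg$. Apply Proposition \ref{prop:gaga} to $Z$ and to $X_S^\alg$. This identifies the functor in question with $\cM_{Z^{\mathrm{an}}}$, and Theorem \ref{thm:main} applies.
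\end{proof}

\subsection{Proof of Theorem \ref{thm:shtukas}}
The space $\Sht$ is a $G(E)$-torsor over an open subset of a Schubert cell in the $B_\dR^+$-Grassmannian \cite[Lecture 23]{SW}. So its closed subspace $\Sht^\tau$ is a separated locally spatial diamond, locally of finite $\dimtrg$. We may assume that it is nonempty. By (D4), we may extend the base to an algebraically closed field over which there is a point $\alpha_0 \in \Sht^\tau$.

Let $X$ be the schematic curve of this field. It is a Dedekind scheme over $E$. Let $\infty \in X$ be the leg, and let $\xi$ be a uniformizer there. For an affinoid $T$ over the base field, we write $X_T$ for the schematic curve in this proof. We write $B^+(T)$ for its completed ring along $\infty$, and $B(T) = B^+(T)[1/\xi]$.

\emph{Step 1: a homogeneous space.} The normal subgroup $G' \subset G$ defines smooth affine group schemes $\cG_1 \subset \underline{\mathrm{Aut}}(\cE_1)$ and $\cG_b \subset \underline{\mathrm{Aut}}(\cE_b)$ over $X$. Let $Q \to X \setminus \infty$ be the scheme of isomorphisms $\cE_1 \to \cE_b$ that induce $\tau$. The group $\cG_b \times_X \cG_1$ acts transitively on $Q$, by $(g,h) \cdot \alpha = g\alpha h^{-1}$.

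Let $H \subset \cG_b \times_X \cG_1$ be the schematic closure of the stabilizer of $\alpha_0$. It is a flat closed subgroup scheme. It is smooth, since all residue fields of $X$ have characteristic $0$. Over a noetherian base of dimension one, the quotient of a group scheme of finite type by a flat closed subgroup is a scheme \cite[Th\'eor\`eme 4.C]{Anantharaman}. So
\[ Z = (\cG_b \times_X \cG_1)/H \]
is a smooth, separated and quasi-compact $X$-scheme, with $Z|_{X \setminus \infty} = Q$. Let $\cM_Z$ be its v-sheaf of sections, as in Corollary \ref{cor:schemes}.

\emph{Step 2: $\cM_Z = \Sht^\tau$.} Bhatt's form of the Beauville--Laszlo theorem \cite[Theorem 1.4]{Bhatt} shows that $X_T$ is the pushout of $X_T \setminus \infty$ and $\mathrm{Spec}\,B^+(T)$ along $\mathrm{Spec}\,B(T)$, in qcqs algebraic spaces. Since $Z$ is separated, $\cM_Z(T)$ is therefore the set of $\alpha \in Q(X_T \setminus \infty)$ whose image in $Q(B(T))$ extends to $Z(B^+(T))$.

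By the Cartan decomposition, we can trivialize $\cE_1$ and $\cE_b$ over the completed local ring at $\infty$ so that $\alpha_0 = \mu(\xi)$. (If one uses the opposite sign convention for types, replace $\mu$ by $\mu^{-1}$.) At a geometric point, the ring $B^+$ is strictly henselian. As $H$ is smooth, we get $Z(B^+) = G'(B^+)\mu(\xi)G'(B^+)$ there. So every $\alpha \in \cM_Z(T)$ has type $\mu$, and $\cM_Z$ is a subsheaf of $\Sht^\tau$.

Conversely, let $\alpha \in \Sht^\tau(T)$. The Schubert cell is an orbit of the positive loop group \cite[Proposition VI.2.4]{FS}. So after replacing $T$ by a strictly totally disconnected v-cover, we can write $\alpha = g_1\mu(\xi)g_2$ with $g_i \in G(B^+(T))$. Since $\alpha$ and $\alpha_0$ both induce $\tau$, the product $g_1g_2$ maps to $1$ in $G/G'$.

A maximal torus containing $\mu$ maps smoothly onto $G/G'$. Hence it has a $B^+(T)$-point $t$ with the same image as $g_1$. Then
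\[ \alpha = (g_1t^{-1})\,\mu(\xi)\,(tg_2), \]
and both outer factors lie in $G'(B^+(T))$. So $\alpha$ lies in $\cM_Z$ v-locally, and hence $\cM_Z = \Sht^\tau$.

\emph{Step 3: the tangent bundle.} Let $\alpha$ be a geometric point of rank one, and let $\mathfrak{g}' = \mathrm{Lie}\,G'$. Since $Z$ is homogeneous and $H$ is smooth, the differential of the action
\[ \mathrm{Lie}\,\cG_b \oplus \mathrm{Lie}\,\cG_1 \to \alpha^*T_{Z/X} \]
is surjective. Away from $\infty$, the target is identified with $\mathfrak{g}' \otimes \cO$, and the map is $(y,y') \mapsto \mathrm{Ad}(\alpha^{-1})y - y'$. So $\alpha^*T_{Z/X}$ is the modification of $\mathfrak{g}' \otimes \cO$ at $\infty$ given by the lattice
\[ \mathfrak{g}' \otimes B^+ + \mathrm{Ad}(\alpha^{-1})\big(\mathrm{Lie}\,\cG_b \otimes B^+\big). \]
Decomposing into root spaces shows that its degree is $\langle 2\rho_G,\mu\rangle$.

This is the bundle denoted $\cE^\circ_{\max}$ in \cite{Howe}. It is proved in \cite[\S 2.3]{Howe} that its slopes are all positive if and only if $\alpha$ is not very special. Thus $\cM_Z^\sm$ is the complement of the very special locus, and Corollary \ref{cor:schemes} finishes the proof. \qed

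\begin{remark}
The scheme $Z$ plays the role of the explicit varieties constructed in \cite{IW} for EL data. The results of Raynaud on homogeneous spaces \cite{Raynaud} should imply that $Z$ is quasi-projective, in which case \cite{FS} would also suffice for the last step. Corollary \ref{cor:schemes} makes it unnecessary to check this.
\end{remark}

\end{document}
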